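\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\subjclass[2020]{Primary 35G25, 35D30. Secondary 35Q53, 35A01}
\keywords{Camassa-Holm equation, Degasperis-Procesi equation, $b$-family, weak solutions, non-existence, critical space}

\title[Optimal initial data]{The optimal class of initial data for the Camassa-Holm and related equations}
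\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real $b$ we find the exact set of initial data for which the $b$-family of shallow water equations has a weak solution. On the torus, the Camassa-Holm equation is solvable if and only if the initial slope is integrable and its positive part is square integrable. The Degasperis-Procesi equation is solvable if and only if the datum has a lower semicontinuous, locally integrable primitive. Uniformly local versions hold on the line. For $b<1$ and $b>3$, weak solutions are unique and Lipschitz inside their time interval, and a generic datum in $H^{3/2}$ has none. For $1<b<3$, the dissipative flow is global and continuous on the whole optimal class.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which initial data can be evolved at all by the Camassa-Holm equation, the Degasperis-Procesi equation and the other members of the $b$-family, on the line and on the torus. The answer is a necessary and sufficient condition for each value of the parameter, so we treat the whole family from the start.

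We study the Cauchy problem
\begin{equation}\label{eq:b}
\left\{\begin{aligned}
u_t-u_{txx}+(b+1)uu_x&=bu_xu_{xx}+uu_{xxx},\quad t>0,\ x\in\K,\\
u(0,x)&=u_0(x),
\end{aligned}\right.
\end{equation}
where $b\in\R$ and $\K$ is $\R$ or $\T=\R/2\pi\mathbb Z$. This family, studied by Holm and Staley \cite{HS}, contains two integrable models of shallow water waves: the Camassa-Holm (CH) equation \cite{FF,CH} for $b=2$ and the Degasperis-Procesi (DP) equation \cite{DP} for $b=3$. With $G(x)=\frac12e^{-|x|}$, it takes the form
\begin{equation}\label{eq:weak}
u_t+\Big(\frac{u^2}2+P\Big)_x=0,\qquad P=G*h,\qquad h=\frac b2u^2+\frac{3-b}2u_x^2 .
\end{equation}

The problem \eqref{eq:b} is locally well-posed in $H^s$ for $s>3/2$ \cite{LO,EY}. For CH this has been extended to the spaces $B^{1+1/r}_{r,1}$ with $r<\infty$ \cite{Dan,YYG} and to Lipschitz data \cite{DKT,LPS}; see \cite{ZY} for the Triebel-Lizorkin scale. Ill-posedness for $s<3/2$ was shown in \cite{Byers,HGH}. Guo, Liu, Molinet and Yin \cite{GLMY} proved norm inflation at $s=3/2$ for $1<b\le3$, and Guo and Ye \cite{GY} did so for all $b\ne1$. For the related Hunter-Saxton equation, Guelmame and Houamed \cite{GH} recently found data whose solutions leave the critical space at once.

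These results concern the persistence of a given regularity, and they do not decide whether a solution exists. Indeed, CH has global weak solutions for all data in $H^1$ \cite{XZ,BC1,BC2}, and the dissipative one is unique \cite{Jam,Gru}. DP has entropy solutions for data in $L^1\cap BV$ or $L^2\cap L^4$ \cite{CK}. For the other values of $b$ no coercive conserved quantity is available, and the global weak solutions of \cite{EY} require a sign condition on $u_0-u_0''$. We know of no value of $b$ for which the set of solvable data has been identified.

We identify this set, asking of a solution only what is needed to write down \eqref{eq:weak}. Functions on $\T$ are viewed as periodic functions on $\R$. Given $u_0\in\mathcal D'(\R)$, we call $u$ a \emph{weak solution} on $[0,T]$ if
\begin{equation}\label{eq:class}
\sup_{a\in\R}\int_0^T\!\!\int_a^{a+1}\big(u^2+|3-b|\,u_x^2\big)\,dxdt<\infty
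\end{equation}
(the second term is absent if $b=3$), and if for all $\varphi\in C_0^\infty([0,T)\times\R)$
\[
\int_0^T\!\!\int_\R\Big(u\varphi_t+\Big(\frac{u^2}2+P\Big)\varphi_x\Big)dxdt+\langle u_0,\varphi(0)\rangle=0 .
\]
This includes every distributional solution in $L^2(0,T;H^1(\K))$, and in $L^2((0,T)\times\K)$ if $b=3$. No energy or entropy inequality is imposed.

Write $\norm{f}_{L^r_\ul}=\sup_a\norm{f}_{L^r(a,a+1)}$. For $b\ne3$, let $X_b$ be the set of $u_0\in L^\infty(\R)$ with $u_0'\in L^1_\ul$ such that
\[
\begin{array}{ll}
(u_0')_+\in L_\ul^{p},\quad p=\frac2{b-1},&\text{if }1<b<3,\\[4pt]
e^{\e u_0'}\in L^1_\ul\text{ for some }\e>0,&\text{if }b=1,\\[4pt]
(b-1)u_0'\text{ is bounded from below},&\text{if }b<1\text{ or }b>3.
\end{array}
\]
Let $X_3$ be the set of distributions $u_0=M_0'$, where $M_0:\R\to\R\cup\{+\infty\}$ is lower semicontinuous and
\begin{equation}\label{eq:X3}
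\Lambda:=\sup_{a\in\R}\int_{a-1}^{a+1}\big(M_0(x)-m(a)\big)dx<\infty,\qquad m(a):=\min_{[a-1,a+1]}M_0 .
\end{equation}

\begin{thm}\label{thm1}
Let $b\in\R$ and $u_0\in\mathcal D'(\R)$. The problem \eqref{eq:b} has a weak solution on $[0,T]$ for some $T>0$ if and only if $u_0\in X_b$. If $u_0$ is periodic, the solution can be chosen periodic.
\end{thm}

\begin{cor}\label{cor}
Every $u_0\in H^s(\K)$ has a weak solution if and only if
\[
\begin{array}{ll}
s>3/2,&\text{when }b<1\text{ or }b>3,\\
s\ge\max\{1,\,2-b/2\},&\text{when }1\le b<3,\\
s>-1/2,&\text{when }b=3.
\end{array}
\]
For all other $s$, the data having a weak solution on some time interval form a meagre subset of $H^s(\K)$.
\end{cor}

Our second theorem describes the evolution on $X_b$. For $1<b<3$ we call a weak solution on $[0,T]$ \emph{dissipative} if
\begin{itemize}
\item[(D1)] $u_x$ is bounded from above on $[\e,T]\times\R$ for every $\e>0$;
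\item[(D2)] $(u_x(t))_+\to(u_0')_+$ in $L^p_\loc$ as $t\to0$.
\end{itemize}
In the same range, we say that $f_n\to f$ in $X_b$ if $\norm{f_n}_{L^\infty}+\norm{f_n'}_{L^1_\ul}+\norm{(f_n')_+}_{L^p_\ul}$ is bounded, $f_n\to f$ in $W^{1,1}_\loc$, and $(f_n')_+\to(f')_+$ in $L^p_\loc$.

\begin{thm}\label{thm2}
(1) If $b\le1$ or $b>3$, there is at most one weak solution on $[0,T]$ with a given datum. If moreover $b\ne1$, every weak solution satisfies, for some constant $K$,
\begin{equation}\label{eq:lip}
\norm{u_x(t)}_{L^\infty}\le K+\frac{2}{|b-1|\min\{t,T-t\}},\qquad 0<t<T.
\end{equation}

(2) If $1<b<3$, every $u_0\in X_b$ has a unique dissipative solution, and it exists for all $t\ge0$. If $u_0^n\to u_0$ in $X_b$ and $t_n\to t$, then $u^n(t_n)\to u(t)$ in $X_b$.
\end{thm}

\begin{rem}
Some comments are in order.

(1) For $b<1$ and $b>3$, the norm inflation of \cite{GY} becomes non-existence of any weak solution for generic data in $H^{3/2}$. Also, a strong solution that blows up at time $T^*$ has no weak continuation beyond $T^*$. This follows from Theorem \ref{thm2}(1), since blow-up forces the $W^{1,\infty}$ norm to be unbounded \cite{EY}. For $1\le b\le3$, in contrast, the threshold of solvability falls from $3/2$ to $1$ and then jumps to $-1/2$.

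(2) For CH, the space $H^1$ is optimal among the spaces $H^s$, but it is strictly smaller than $X_2$: the negative part of the slope may carry infinite energy. Theorem \ref{thm2}(2) contains the uniqueness theorem of \cite{Jam}, because the energy inequality assumed there implies (D2).

(3) The class $X_3$ contains all finite measures and almost every sample of periodic white noise. The DP solution that we construct is bounded for each $t>0$ and satisfies the entropy condition $u_x\le C/t$. For DP we prove only local existence. Remark \ref{remlast} shows that unconditional uniqueness fails for all $1<b\le3$. We do not treat the Novikov equation.

(4) We study weak solutions through their possibly non-unique characteristics, following Dafermos \cite{Daf} and Jamr\'oz \cite{Jam}. Freezing collapsed particles is the idea of Bressan and Constantin \cite{BC2}. Formula \eqref{eq:qz} is modelled on the representation formula of Sarria and Saxton \cite{SS} for the generalized Proudman-Johnson equation, and for DP we perturb the Lax-Oleinik formula. The new points are the necessary conditions, a fixed point argument in a norm that is integrated in time, and the maximum principle in Lemma \ref{lem:max}, which takes the place of the energy.
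\end{rem}

\section{Preliminaries}

\subsection{Notations}
A dot denotes the derivative in $t$, and AC means locally absolutely continuous. We put $\theta=(b-1)/2$, so that $h=\frac b2u^2+(1-\theta)u_x^2$ and $p=1/\theta$. We also put
\[
\E(s)=(1+\theta s)_+^{1/\theta}\quad(\theta\ne0),\qquad \E(s)=e^s\quad(\theta=0).
\]
We often use the formula $\int_{y(\alpha)}^{y(\beta)}f\,dx=\int_\alpha^\beta f(y)y'\,d\xi$, valid for $f\in L^1_\loc$ and $y$ nondecreasing and AC.

The weak formulation is equivalent to the identity
\begin{equation}\label{eq:Psi}
u(t)=u_0-\partial_x\Psi(t),\qquad \Psi(t,x)=\int_0^t\Big(\frac{u^2}2+P\Big)(s,x)\,ds,
\end{equation}
for a.e.\ $t$. We use it to define the distribution $u(t)$ for every $t\in[0,T]$. Weak solutions can be restarted and concatenated, and $u(T-t,-x)$ is a weak solution whenever $u$ is.

\subsection{Useful Lemmas}
In this subsection $b\ne3$. Let $u$ be a weak solution. For a.e.\ $t$ we have $u(t)\in H^1_\loc$, $P(t)\in C^1$ and $P-P_{xx}=h$. For a bounded interval $J$ put
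\[
k_J(t)=\sup_{x\in J}\big((1+|b|)u^2+G*|h|\big)(t,x).
\]
It dominates $u^2$, $|P|$, $|P_x|$ and $|\frac b2u^2-P|$ on $J$. By \eqref{eq:class}, the Sobolev inequality and $G(x+a)\le e^{|a|}G(x)$, the integral $\int_0^Tk_J\,dt$ has a bound that depends on $J$ only through its length. A \emph{characteristic} is an AC solution of $\dot y=u(t,y)$.

\begin{lem}\label{lem:char}
The solution $u$ is bounded and continuous on $[0,T]\times\R$. Every point lies on a characteristic defined on $[0,T]$. Every characteristic is $C^1$, and $\dot y$ is AC with $\ddot y=-P_x(t,y)$.
\end{lem}

\begin{proof}
Characteristics exist locally by Carath\'eodory's theorem. If one of them meets $N$ intervals $[n,n+1]$, then $(N-2)_+^2\le T\int\dot y^2dt\le CN$. Hence it extends to $[0,T]$ and stays in an interval of uniformly bounded length.

Let $\chi_\e$ be a standard mollifier, $\e\le1$, and $u^\e(t)=\chi_\e*u(t)$. By \eqref{eq:Psi},
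\[
\frac d{dt}u^\e(t,y(t))=\int\chi_\e(y-x)\big[(u(t,y)-u(t,x))u_x(t,x)-P_x(t,x)\big]dx .
\]
The first term is bounded by $C\e^{-1}(\int_{|x-y|<\e}|u_x|)^2\le C\int_{|x-y|<\e}u_x^2$, which tends to $0$ in $L^1(0,T)$. So the right side tends to $-P_x(t,y)$ in $L^1(0,T)$, while $u^\e(t,y)\to\dot y$ for a.e.\ $t$. Thus $\ddot y=-P_x(t,y)$, and $u^\e(t,y(t))\to\dot y(t)$ for every $t$. Moreover, $u^\e(t,y(t))$ and its derivative are bounded in $L^1(0,T)$, uniformly in $\e$ and $y$. Therefore $u^\e$ is uniformly bounded and converges everywhere. Its limit represents $u(t)$ for each $t$.

Finally, let $(t_n,x_n)\to(t,x)$ and take characteristics $y_n$ through these points. Since $|\ddot y_n|\le k_J$ for a fixed $J$, a subsequence converges in $C^1$ to a characteristic $y$ through $(t,x)$. Along it, $u(t_n,x_n)=\dot y_n(t_n)\to\dot y(t)=u(t,x)$.
\end{proof}

All characteristics that meet a given unit interval at a given time stay in an interval $J$ of length $\ell=1+2T\norm u_{L^\infty}$. We write $k=k_J$ and fix $K\ge1$, independent of $J$, with $\int_0^Tk\,dt\le K$. The maximum and the minimum of two characteristics are characteristics, so finitely many of them can always be chosen ordered.

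For two such characteristics $y_1\le y_2$, the \emph{gap} $L=y_2-y_1$ satisfies
\begin{equation}\label{eq:gap}
\ddot L=-\int_{y_1}^{y_2}P_{xx}\,dx=\int_{y_1}^{y_2}\Big((1-\theta)u_x^2+\frac b2u^2-P\Big)dx .
\end{equation}
Where $L>0$ put $V=\dot L/L$. Since $\int_{y_1}^{y_2}u_x^2\ge LV^2$, we get
\begin{equation}\label{eq:V}
\dot V\ge-\theta V^2-k\quad\text{if }\theta<1,\qquad\qquad\dot V\le-\theta V^2+k\quad\text{if }\theta>1 .
\end{equation}

The next lemma concerns a single particle. Let $u_0\in X_b$ and $v_0=u_0'$. For a.e.\ $\xi$ put $e(s)=\E(sv_0(\xi))$. There is $s_0\in(0,1]$, independent of $\xi$, such that $e'$ is monotone and absolutely continuous on $[0,s_0]$, and
\begin{equation}\label{eq:Omega}
\Omega(\xi):=1+\max_{[0,s_0]}|e'|\quad\text{belongs to }L^1_\ul .
\end{equation}
Indeed, if $0<\theta<1$ we take $s_0=1$, and $|e'|\le|v_0|(1+(v_0)_+)^{p-1}$. If $\theta=0$ we take $s_0\le\e/2$. In the other cases we choose $s_0$ with $1+\theta s_0v_0\ge1/2$, and then $|e'|\le C|v_0|$. Note that $0\le e\le\Omega$.

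Given measurable functions $U(t),\mu(t)$ with $|U|,|\mu|\le R$, consider
\begin{equation}\label{eq:particle}
\dot q=(\mu+\nu)q,\qquad\dot\nu=\theta\big(U^2-(\mu+\nu)^2\big),\qquad q(0)=1,\quad\nu(0)=v_0(\xi).
\end{equation}
In the application, $q$ is the Jacobian of the flow, $\mu+\nu$ is the slope, and $\mu$ is the increment of a primitive of $u$ along the flow. Subtracting $\mu$ from the slope removes $P$, which is only integrable in time.

Let $\nu_*$ solve the second equation with $\nu_*(0)=0$. Put
\[
A(t)=\exp\int_0^t(\mu+\nu_*)\,ds,\qquad\sigma(t)=\int_0^tA^{-2\theta}\,ds,
\]
and define
\begin{equation}\label{eq:qz}
q=A\,e(\sigma),\qquad z=\nu_*q+A\dot\sigma\,e'(\sigma).
\end{equation}

\begin{lem}\label{lem:particle}
There is $T_0=T_0(b,R,s_0)>0$ such that for $T\le T_0$ the following hold on $[0,T]$, with $C=C(b,R)$.

(1) We have $\dot q=\mu q+z$. As long as $q>0$, the pair $(q,z/q)$ is the solution $(q,\nu)$ of \eqref{eq:particle}. The function $q$ can vanish only if $0<\theta<1$, and then $q=z=0$ from that time on.

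(2) $z$ is AC, $q\le2\Omega$, $|z|\le6\Omega$, $|q-1|\le CT\Omega$ and $\int_0^T|\dot z|\,dt\le C\Omega$.

(3) For two pairs $(U_i,\mu_i)$, with $d=\int_0^T(|U_1-U_2|+|\mu_1-\mu_2|)\,dt$,
\[
\sup_t|q_1-q_2|\le C\Omega d,\qquad\int_0^T|z_1-z_2|\,dt\le CT\Omega d .
\]
\end{lem}

\begin{proof}
Choose $T_0\le s_0/2$ so small that $|\nu_*|\le1$ and $\frac12\le A,\dot\sigma\le2$. Where $q>0$,
\begin{equation}\label{eq:nu}
\frac zq=\nu_*+\frac{v_0\dot\sigma}{1+\theta v_0\sigma}.
\end{equation}
Differentiating, and using $\ddot\sigma=-2\theta(\mu+\nu_*)\dot\sigma$, gives (1). Part (2) follows since $\nu_*,A,\dot\sigma$ are Lipschitz and $e'$ is monotone.

By Gronwall's lemma, the differences of $\nu_*$, $A$ and $\dot\sigma$ are at most $Cd$. Hence $\eta:=\sup|\sigma_1-\sigma_2|\le CTd$. For (3) it remains to estimate the difference of $e'(\sigma)$. Extend $e'$ by constants outside $[0,s_0]$. As it is monotone and $\dot\sigma_1\ge\frac12$,
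\[
\int_0^T|e'(\sigma_1)-e'(\sigma_2)|\,dt\le2\int_\R|e'(s+\eta)-e'(s-\eta)|\,ds\le8\eta\,\Omega .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Necessity for $b\ne3$}
Let $u$ be a weak solution. By Lemma \ref{lem:char}, $u_0$ is bounded and continuous.

\emph{Step 1: $u_0$ is AC and $u_0'\in L^1_\ul$.}
In a unit interval $I$ take finitely many non-overlapping intervals $[\alpha_i,\beta_i]$ of total length $\delta>0$. Choose ordered characteristics from their endpoints, and let $S(t)$ be the sum of the corresponding gaps. Then $S(0)=\delta$ and $\dot S(0)=\Delta:=\sum_i(u_0(\beta_i)-u_0(\alpha_i))$. By \eqref{eq:gap},
\[
|\dot S(t)-\Delta|\le\omega(t):=\int_0^t\Big(|1-\theta|\int_Ju_x^2\,dx+\ell k\Big)ds .
\]
Since $S\ge0$, this gives
\begin{equation}\label{eq:neg}
\Delta\ge-\delta/t-\omega(t),\qquad0<t\le T.
\end{equation}
Given $\eta>0$, fix $t$ with $\omega(t)\le\eta$. Then $\Delta\ge-2\eta$ for small $\delta$. If $\Delta\ge2\eta$, then $\dot S\ge\eta$ on $[0,t]$. As $\dot S^2\le S\int_Ju_x^2$, we obtain
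\[
\eta\log\Big(1+\frac{\eta t}\delta\Big)\le\int_0^t\frac{\dot S^2}S\,ds\le\int_0^T\!\!\int_Ju_x^2\,dxdt ,
\]
which is false for small $\delta$. So $|\Delta|\le2\eta$ for small $\delta$, and $u_0$ is AC. Taking $t=T$ in \eqref{eq:neg} bounds $\norm{(u_0')_-}_{L^1(I)}$ uniformly in $I$. Since $u_0$ is bounded, $u_0'\in L^1_\ul$.

\emph{Step 2: the case $0\le\theta<1$.}
Put $\tau=\min\{T,1/(4K)\}$. Consider a gap with $0<L(0)\le1$ and $a:=V(0)\ge4K$. While $V>0$, the gap increases, and by \eqref{eq:V} the function $w=V+\int_0^tk\ge V$ satisfies $\dot w\ge-\theta w^2$. Hence
\[
V(t)\ge\frac a{1+\theta at}-K .
\]
The right side is at least $K$ on $[0,\tau]$, so the inequality holds on all of $[0,\tau]$. Integration gives $L(\tau)\ge e^{-1/4}L(0)\E(\tau a)$.

Divide a unit interval $I$ into $n$ equal parts, and let $a_1,\dots,a_n$ be the difference quotients of $u_0$ on them. If $a_i<4K$, then $\E(\tau a_i)\le\E(1)\le3$. For ordered characteristics, the gaps at time $\tau$ add up to at most $\ell$. Therefore
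\[
\frac1n\sum_{i=1}^n\E(\tau a_i)\le3+2\ell .
\]
By Fatou's lemma $\int_I\E(\tau u_0')\,dx\le3+2\ell$. Thus $u_0\in X_b$.

\emph{Step 3: the cases $\theta<0$ and $\theta>1$.}
By \eqref{eq:V}, the function $\tilde V=-\sgn(\theta)V$ satisfies $\frac d{dt}\tilde V\ge|\theta|\tilde V^2-k$. Suppose that $0<L(s)\le1$ and $\tilde V(s)>K$ at some time $s<T$. As long as $L>0$, the function $w=\tilde V+\int_s^tk-K\le\tilde V$ is positive and nondecreasing, and $\dot w\ge|\theta|w^2$.

We claim that $L>0$ on $[s,T]$. If $\theta<0$, this holds because $L$ increases. If $\theta>1$, then $L$ decreases, and $\ddot L\le kL$ by \eqref{eq:gap}. At a first zero $t_*$ of $L$ we would have $\dot L(t_*)=0$, because $y_1(t_*)=y_2(t_*)$. Then $-\dot L(s)=\int_s^{t_*}\ddot L\le KL(s)$, which contradicts $\tilde V(s)>K$.

So $w$ is finite on $[s,T]$, which forces $w(s)<1/(|\theta|(T-s))$. The initial points of the gap were arbitrary, and therefore
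\begin{equation}\label{eq:onesided}
-\sgn(\theta)\,u_x(s,\cdot)\le K+\frac1{|\theta|(T-s)},\qquad0\le s<T.
\end{equation}
For $s=0$ this gives $u_0\in X_b$. Applying \eqref{eq:onesided} also to $u(T-t,-x)$, we obtain \eqref{eq:lip}.

\subsection{Sufficiency for $b\ne3$}\label{sec:exist}
Let $u_0\in X_b$. Constants may now depend on $R$ and $\norm\Omega_{L^1_\ul}$.

\emph{Step 1: the fixed point.}
Take any $R\ge R_0:=3(\norm{u_0}_{L^\infty}+6\norm\Omega_{L^1_\ul})$. Let $\mathcal B_R$ be the set of measurable pairs $(U,\mu)$ on $[0,T]\times\R$ with $|U|,|\mu|\le R$. It is complete for the metric
\[
D=\esssup_\xi\int_0^T\big(|U_1-U_2|+|\mu_1-\mu_2|\big)(t,\xi)\,dt .
\]
For $(U,\mu)\in\mathcal B_R$ define $q,z$ by \eqref{eq:qz}. By Lemma \ref{lem:particle}(2), for small $T$ we have $\int_a^{a+1}q\,d\xi\ge\frac12$ for all $a$. Hence the linear system
\begin{equation}\label{eq:system}
\tilde U_\xi=q\tilde\mu+z,\qquad\tilde\mu_\xi=q\tilde U-u_0
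\end{equation}
has, for each $t$, exactly one bounded solution. It is given by
\begin{equation}\label{eq:formula}
\tilde U+\tilde\mu=\int_\xi^\infty e^{-\int_\xi^\eta q}(u_0-z)\,d\eta,\qquad
\tilde U-\tilde\mu=\int_{-\infty}^\xi e^{-\int_\eta^\xi q}(u_0+z)\,d\eta .
\end{equation}
The kernels are at most $e^{-n/2}$ when $|\xi-\eta|\ge n$, $n\in\mathbb N$. So $|\tilde U|,|\tilde\mu|\le R_0$.

For two pairs at distance $D$, the kernels differ by at most $Ce^{-|\xi-\eta|/2}(1+|\xi-\eta|)D$, by Lemma \ref{lem:particle}(3). We integrate in $t$ and use the second estimate of Lemma \ref{lem:particle}(3). This shows that the images are at distance at most $CTD$.

Thus there is $T_1=T_1(b,R,s_0,\norm\Omega_{L^1_\ul})\le T_0$ such that, for $T\le T_1$, the map $(U,\mu)\mapsto(\tilde U,\tilde\mu)$ has a unique fixed point in $\mathcal B_R$. It is periodic if $u_0$ is. By \eqref{eq:formula} and Lemma \ref{lem:particle}(2), the fixed point is continuous and is AC in $t$, with
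\begin{equation}\label{eq:BV}
\sup_\xi\int_0^T\big(|\dot U|+|\dot\mu|\big)dt\le C .
\end{equation}
At $t=0$, the solution of \eqref{eq:system} is $(u_0,0)$.

\emph{Step 2: return to the variable $x$.}
Put $y(t,\xi)=\xi+\int_0^tU\,ds$. Since $U_\xi=\mu q+z=\dot q$, we have $y_\xi=q\ge0$. Let $v=\mu+z/q$ where $q>0$, and $v=0$ elsewhere. Then $U_\xi=vq$, so $U(t,\cdot)$ is constant wherever $y(t,\cdot)$ is. The relation $u(t,y(t,\xi))=U(t,\xi)$ therefore defines a bounded continuous function $u$. By the change of variables formula, $u(t)$ is AC, and $u_x(t,y)=v$ for a.e.\ $\xi$ with $q>0$.

From \eqref{eq:particle},
\begin{equation}\label{eq:zdot}
\dot z=\theta U^2q+(1-\theta)v^2q-\mu\dot q .
\end{equation}
As $\theta\ne1$, Lemma \ref{lem:particle}(2) gives $\int_0^Tv^2q\,dt\le C\Omega$. Since $|y-\xi|\le RT$, this proves \eqref{eq:class}. In particular $P$ is defined.

\emph{Step 3: the equation.}
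Put $\Pi=\frac12U^2-\dot\mu$ and $\Xi=-\dot U$. Differentiate \eqref{eq:system} in $t$, and use \eqref{eq:zdot} and $U_\xi=\dot q$. For a.e.\ $t$ we find
\[
\Pi_\xi=q\,\Xi,\qquad\Xi_\xi=q\,\big(\Pi-h(t,y)\big).
\]
The pair $(P,P_x)(t,y)$ solves the same system. Hence
\[
\big(\Pi-P(t,y)\big)\pm\big(\Xi-P_x(t,y)\big)=c_\pm(t)e^{\pm y}.
\]
By \eqref{eq:BV} and \eqref{eq:class}, the left side is bounded in $L^1(0,T)$ uniformly in $\xi$. Letting $\xi\to\pm\infty$ gives $c_\pm=0$, so $\dot U=-P_x(t,y)$. For a test function $\varphi$ we conclude that
\begin{align*}
\frac d{dt}\int\varphi u\,dx=\frac d{dt}\int\varphi(t,y)Uq\,d\xi
&=\int\big(\varphi_tu+\varphi_xu^2-\varphi P_x+\varphi uu_x\big)dx\\
&=\int\Big(\varphi_tu+\varphi_x\Big(\frac{u^2}2+P\Big)\Big)dx .
\end{align*}
Thus $u$ is a weak solution with datum $u_0$.

\subsection{The case $b=3$}\label{sec:DP}
Here $P=\frac32G*u^2\ge0$.

\emph{Necessity.}
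The function $\Psi$ in \eqref{eq:Psi} is nonnegative and nondecreasing in $t$, and $\Psi(T)\in L^1_\ul$. For $t$ in a set $\Sigma$ of full measure, $u(t)\in L^2_\loc$. Hence $u_0$ has a primitive $M_0\in L^1_\loc$. For $t\in\Sigma$, the primitive $M(t)=M_0-\Psi(t)$ of $u(t)$ has a continuous representative. These representatives increase as $t\downarrow0$, and they converge a.e.\ to $M_0$. So $\sup_{t\in\Sigma}M(t)$ is a lower semicontinuous representative of $M_0$, and we use it from now on.

Given $a$, there is $t\in\Sigma$ with $\int_{a-1}^{a+1}u(t)^2dx\le C/T$. Since $M_0\ge M(t)$ everywhere,
\[
\int_{a-1}^{a+1}(M_0-m(a))\,dx\le\int_{a-1}^{a+1}\Psi(T)\,dx+2\int_{a-1}^{a+1}|u(t)|\,dx .
\]
The right side is bounded independently of $a$, which is \eqref{eq:X3}.

\emph{Sufficiency.}
Let $M_0$ satisfy \eqref{eq:X3}. In this part $T\le1$, and constants depend only on $\Lambda$. Averaging $M_0$ over the intersection of two intervals shows that $|m(a)-m(a')|\le\Lambda$ if $|a-a'|\le1$. Hence
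\begin{equation}\label{eq:M0low}
M_0(x')\ge m(x)-\Lambda(1+|x-x'|)\qquad\text{for all }x,x'.
\end{equation}
Put $R=3\Lambda+1$. Let $\mathcal C$ be the set of measurable $\rho\ge0$ on $(0,T)\times\R$ with $\norm{\int_0^T\rho\,dt}_{L^1_\ul}\le R$. For $\rho\in\mathcal C$ set
\[
P=3G*\rho,\qquad\Phi=\int_0^tP\,ds,\qquad B=\Phi_x .
\]
Then $\Phi$ and $B$ are continuous, and $|B|\le\Phi\le6R$. Define
\begin{equation}\label{eq:W}
W_\rho(t,x)=\inf_{\gamma(t)=x}\Big\{M_0(\gamma(0))+\int_0^t\Big(\frac12\dot\gamma^2+\dot\gamma B(s,\gamma)\Big)ds\Big\},
\end{equation}
where $\gamma\in H^1(0,t)$. We establish three properties of $W=W_\rho$.

(a) \emph{Only short curves matter.} By \eqref{eq:M0low}, a curve of length $l=\int|\dot\gamma|$ costs at least
\[
m(x)-\Lambda+\frac{l^2}{2t}-(\Lambda+6R)l .
\]
So $W\ge m(x)-\Lambda-1$ if $T$ is small. By \eqref{eq:X3}, there is $x'$ with $|x'-x|\le t^{1/3}$ and $M_0(x')\le m(x)+\Lambda t^{-1/3}$. The segment from $x'$ to $x$ gives $W\le m(x)+Ct^{-1/3}$. Hence the infimum may be restricted to curves with $l\le C_1t^{1/3}$.

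Constant pieces of a curve cost nothing, so $W\le M_0$ and $W$ is nonincreasing in $t$. By lower semicontinuity, $W(t,x)\uparrow M_0(x)$ as $t\downarrow0$. The lower bound on $W$ gives $\norm{M_0-W(T)}_{L^1_\ul}\le R$.

(b) \emph{Lipschitz bound in $x$.} Since $\Phi(t,\gamma(t))=\int_0^t(P+\dot\gamma B)(s,\gamma)\,ds$, the function $M=W-\Phi$ satisfies
\begin{equation}\label{eq:M}
M(t,x)=\inf_{\gamma(t)=x}\Big\{M_0(\gamma(0))+\int_0^t\Big(\frac12\dot\gamma^2-P(s,\gamma)\Big)ds\Big\}.
\end{equation}
Replace $\gamma(s)$ by $\gamma(s)+\eta s/t$, with $|\eta|\le1$. The kinetic term changes by at most $|\eta|l/t+\eta^2/(2t)$. The other term changes by at most $C|\eta|$, because $\int_0^T\sup_J|P_x|\,dt\le C$ for intervals $J$ of bounded length. Hence $|M_x|+|W_x|\le Ct^{-2/3}$.

(c) \emph{The Hamilton-Jacobi equation.} For $0<\tau<t$, dynamic programming gives
\[
W(t,x)=\inf_{\gamma(t)=x}\Big\{W(t-\tau,\gamma(t-\tau))+\int_{t-\tau}^t\Big(\frac12\dot\gamma^2+\dot\gamma B\Big)ds\Big\}.
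\]
By (b), for small $\tau$ only curves of length $O(\tau)$ matter here, and $W$ is locally Lipschitz for $t>0$. At a point of differentiability, divide by $\tau$ and use the continuity of $B$. We get $W_t=\inf_c\{\frac12c^2-c(W_x-B)\}$, that is,
\[
-W_t=\tfrac12M_x^2\le Ct^{-4/3}\quad\text{a.e.}
\]

By (a) and (c), the map $\mathcal T\rho=-\partial_tW_\rho$ sends $\mathcal C$ into itself, and $B_{\mathcal T\rho}=3G'*(M_0-W_\rho)$. By (a) again,
\[
\norm{W_{\mathcal T\rho_1}-W_{\mathcal T\rho_2}}_{L^\infty}\le C_1T^{1/3}\norm{B_{\mathcal T\rho_1}-B_{\mathcal T\rho_2}}_{L^\infty}\le3C_1T^{1/3}\norm{W_{\rho_1}-W_{\rho_2}}_{L^\infty},
\]
and the last norm is finite. For small $T$, the functions $W_{\mathcal T^n0}$ therefore converge uniformly. The limit $W$ keeps the bounds in (a)--(c) and increases to $M_0$ as $t\downarrow0$. So $\rho=-W_t$ belongs to $\mathcal C$, and $B_\rho=3G'*(M_0-W)$ is the uniform limit of $B_{\mathcal T^n0}$. It follows that $W_\rho=W$.

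Put $u=M_x$. Then $\rho=\frac12u^2$ and $M=M_0-\int_0^t(\frac12u^2+P)\,ds$. Thus \eqref{eq:class} and \eqref{eq:Psi} hold, and $u$ is a weak solution. If $u_0$ is periodic, we start from the largest lower semicontinuous representative of $M_0$, and then $u$ is periodic.

Finally, $-P_{xx}\le3\rho\le Ct^{-4/3}$. Using the curves $\gamma(s)\pm\eta s/t$ in \eqref{eq:M}, we obtain $u_x\le C/t$. The proof of Theorem \ref{thm1} is complete.

\subsection{Proof of Corollary \ref{cor}}
For the listed values of $s$ we have $H^s\subset X_b$. For $b\ne1,3$ this is the Sobolev embedding, since $\frac12-\frac1p=1-\frac b2$. For $b=1$ it follows from the exponential integrability of functions in $H^{1/2}$. For $b=3$, write $u_0=G*u_0-\partial_x(G'*u_0)$; both convolutions are bounded and continuous.

Let $s$ be any other value, and let $b\ne3$. There are a sign and an exponent $r\in(1,\infty]$ such that $(\pm u_0')_+\in L^r(0,1)$ for all $u_0\in X_b$, while the inequality
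\begin{equation}\label{eq:false}
\norm{f'}_{L^r(0,1)}\le C\norm f_{H^s}
\end{equation}
fails for smooth $f$. We take $r=p$ if $1<b<3$, a large finite $r$ if $b=1$, and $r=\infty$ otherwise. Then $X_b\cap H^s$ is covered by the closed sets
\[
F_n=\{f\in H^s:\ \pm\langle f',\varphi\rangle\le n\norm\varphi_{L^{r'}}\ \text{for all }0\le\varphi\in C_0^\infty(0,1)\}.
\]
If some $F_n$ contained a ball, it would contain a ball with a smooth centre. By the symmetry of this ball, \eqref{eq:false} would hold. So each $F_n$ is nowhere dense.

For $b=3$, let $F_n$ be the set of $f$ whose primitive, normalized to vanish against a fixed test function of integral one, is at least $-n$ on $(0,1)$. The same argument applies, because $H^{s+1}\not\subset L^\infty(0,1)$ for $s\le-1/2$. Baire's theorem completes the proof.

\section{Proof of Theorem \ref{thm2}}

The estimate \eqref{eq:lip} was proved above. We turn to uniqueness, and then to global existence and continuity.

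\subsection{Uniqueness}
A \emph{regular flow} of $u$ is a family of characteristics $y(\cdot,\xi)$ such that $y(0,\xi)=\xi$ and $y(t,\cdot)$ is nondecreasing and AC for each $t$.

\begin{lem}\label{lem:flow}
Let $b\ne3$, and let $u$ be a weak solution on $[0,T]$ with a regular flow. If $1<b<3$, assume also \textup{(D1)}. Put
\[
U=u(t,y),\qquad\mu=\int_0^t\Big(\frac{U^2}2-P(s,y)\Big)ds,\qquad q=y_\xi,
\]
and let $R\ge R_0$ be a bound for $|U|$ and $|\mu|$.

(1) For a.e.\ $\xi$ we have $q\in W^{2,1}(0,T)$ and $\dot q=u_x(t,y)q$. Up to the first zero of $q$, the function $v=\dot q/q$ solves
\begin{equation}\label{eq:riccati}
\dot v=-\theta v^2+\frac b2U^2-P(t,y),\qquad v(0)=u_0'(\xi).
\end{equation}
If $1<b<3$, then $q$ vanishes after its first zero.

(2) For $t\le T_0$, the function $q$ is given by \eqref{eq:qz}. For $t\le T_1$, the pair $(U,\mu)$ is the fixed point of Section \ref{sec:exist}.
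\end{lem}

\begin{proof}
Apply \eqref{eq:gap} to two lines of the flow and change variables. For each $t$ and a.e.\ $\xi$,
\[
y_\xi(t,\xi)=1+tu_0'(\xi)+\int_0^t(t-s)\Big((1-\theta)u_x^2+\frac b2u^2-P\Big)(s,y)\,y_\xi\,ds .
\]
We take the right side as the representative $q$. Then $U_\xi=\dot q$ for each $t$. By the chain rule, also $U_\xi=u_x(t,y)q$ for a.e.\ $(t,\xi)$. So for a.e.\ $\xi$,
\[
\ddot q=(1-\theta)\frac{\dot q^2}q+\Big(\frac b2U^2-P(t,y)\Big)q\qquad\text{where }q>0,
\]
which is \eqref{eq:riccati}. Under (D1), we have $\dot q\le C_\e q$ for $t\ge\e$, so $q$ stays zero once it vanishes. This proves (1).

By \eqref{eq:riccati}, the pair $(q,v-\mu)$ solves \eqref{eq:particle} while $q>0$. By (1) and Lemma \ref{lem:particle}(1), $q$ is given by \eqref{eq:qz} on $[0,T_0]$, and $U_\xi=\dot q=\mu q+z$. Since $\dot U=-P_x(t,y)$, we also have
\[
\mu_\xi=\int_0^t\big(U\dot q+\dot Uq\big)ds=Uq-u_0 .
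\]
Thus $(U,\mu)$ is a bounded solution of \eqref{eq:system}, and (2) follows.
\end{proof}

By Lemma \ref{lem:flow}, two solutions with regular flows and the same datum agree for a short time. We now show that a regular flow exists for a short time in each case of the theorem. In each case we estimate the gaps. The estimate shows that $L(0)=0$ implies $L(t)=0$. Hence characteristics are unique forward in time and form a nondecreasing flow. The same estimate gives absolute continuity.

\emph{Case $b<1$.} By \eqref{eq:onesided}, $u_x$ is bounded from above for $t\le T/2$. So $L(t)\le CL(0)$ there.

\emph{Case $b>3$.} By \eqref{eq:gap}, $\ddot L\le kL$. Gronwall's lemma gives $L(t)\le C(L(0)+|\dot L(0)|)$. Here $\dot L(0)$ is the increment of $u_0$, and $u_0$ is AC.

\emph{Case $b=1$.} By \eqref{eq:V}, the function $\log L+\int_0^t\int_0^sk$ is convex on each interval where $L>0$. It is therefore bounded from below on such an interval. So either $L\equiv0$ or $L>0$ on $[0,T]$, and
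\[
L(t)\le e^{KT}L(0)^{1-t/T}L(T)^{t/T}.
\]
For finitely many non-overlapping gaps issued from a unit interval, H\"older's inequality gives $\sum L_i(t)\le C(\sum L_i(0))^{1/2}$ for $t\le T/2$.

\emph{Case $1<b<3$, with $u$ dissipative.} By (D1), the solution restarted at a time $s>0$ has a unique forward flow, which is Lipschitz in $\xi$. Apply Lemma \ref{lem:flow}(2) to it. The time $T_0$ does not depend on $s$, because $s_0=1$ and the bound for $U,\mu$ in Lemma \ref{lem:particle} can be taken independent of $s$. By \eqref{eq:qz}, for any two characteristics $y_1\le y_2$ and $s\le t\le\min\{T,T_0\}$,
\[
L(t)\le2\int_{y_1(s)}^{y_2(s)}\big(1+(u_x(s,x))_+\big)^pdx .
\]
Letting $s\to0$ and using (D2), we get $L(t)\le2\int_{y_1(0)}^{y_2(0)}(1+(u_0')_+)^pdx$.

Finally, let $t_0$ be the largest time up to which two solutions agree. If $t_0<T$, we restart at $t_0$, where the common value lies in $X_b$ by Theorem \ref{thm1}. For $1<b<3$ and $t_0>0$, the restarted flows are regular by (D1) alone. So the solutions agree beyond $t_0$, a contradiction. This proves all the uniqueness statements.

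\subsection{Continuity for short times}\label{sec:cont}
From now on $1<b<3$. Let $u$ be the solution constructed in Section \ref{sec:exist}, and put $a=\mu+\nu_*$. By \eqref{eq:nu},
\begin{align}
v&\le R+1+\min\{2(v_0)_+,\,4p/t\},\label{eq:ole}\\
v_+^pq&=A\big(a(1+\theta v_0\sigma)_++\dot\sigma v_0\big)_+^p\le C\big(1+(v_0)_+\big)^p.\label{eq:vp}
\end{align}
Thus (D1) holds. Also $u(t)\in X_b$, with bounds that depend only on those of $u_0$.

Let $u_0^n\to u_0$ in $X_b$. We can use the same $R$ and $T$ for all $n$. Let $t_n\to t$ in $[0,T]$. It suffices to prove $u^n(t_n)\to u(t)$ along a subsequence. So we may assume that $v_0^n\to v_0$ a.e., and that the functions $|v_0^n|+(v_0^n)_+^p$ are dominated by one locally integrable function.

The fixed points $(U_n,\mu_n)$ are bounded. They have uniformly bounded variation in $t$ by \eqref{eq:BV}, and they are equicontinuous in $\xi$ on bounded sets by \eqref{eq:system}. By Helly's theorem, a subsequence converges pointwise. Then for a.e.\ $\xi$ the functions $\nu_*,A,\sigma,\dot\sigma,q,z$ converge uniformly in $t$. The tails in \eqref{eq:formula} are uniformly small, so we may pass to the limit there by dominated convergence. This shows that the limit is the fixed point $(U,\mu)$ of $u_0$. It also shows that $(U_n,\mu_n,y_n)(t_n)\to(U,\mu,y)(t)$ locally uniformly.

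Consequently $u^n(t_n)\to u(t)$ locally uniformly, and $(q_n,\dot q_n)(t_n)\to(q,\dot q)(t)$ in $L^1_\loc$. For continuous compactly supported $\varphi\ge0$ and $\psi$,
\[
\int\varphi\,|u^n_x(t_n)-\psi|\,dx=\int\varphi(y_n)\,|\dot q_n-\psi(y_n)q_n|\,d\xi\longrightarrow\int\varphi\,|u_x(t)-\psi|\,dx .
\]
Taking $\psi$ close to $u_x(t)$ in $L^1$ on the support of $\varphi$, we get $u_x^n(t_n)\to u_x(t)$ in $L^1_\loc$. In the same way, \eqref{eq:vp} gives $\int\varphi\,(u_x^n(t_n))_+^p\,dx\to\int\varphi\,(u_x(t))_+^p\,dx$. Together with convergence in measure, this yields convergence of the positive parts in $L^p_\loc$.

So $u^n(t_n)\to u(t)$ in $X_b$. The choice $u_0^n=u_0$, $t_n\to0$ gives (D2). Hence $u$ is dissipative.

\subsection{Global existence}
By \eqref{eq:ole}, after an arbitrarily short time $|u|$ and $u_x$ are bounded from above. The following maximum principle propagates these bounds.

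\begin{lem}\label{lem:max}
Let $1<b<3$, and let $u$ be a weak solution on $[0,T]$ with $u_x$ bounded from above. If $|u_0|\le\lambda$ and $u_0'\le\lambda$, then
\[
|u(t,x)|\le3\lambda e^{5\lambda t},\qquad u_x(t,x)\le3\lambda e^{5\lambda t}.
\]
\end{lem}

\begin{proof}
Since $h\ge0$, the function $\Psi$ in \eqref{eq:Psi} is nonnegative. It is bounded by \eqref{eq:class}, and $\Psi_x=u_0-u$. Put $Y=u_x+\Psi$. Then $(1-\partial_x^2)\Psi=Y-u_0'$, and so
\[
\Psi=G*Y-G'*u_0,\qquad u=G*u_0-G'*Y .
\]
Define
\[
\bar Z(t)=3\lambda e^{5\lambda t}-2\lambda,\qquad\delta(t)=\esssup_x\,\big(Y(t,x)-\bar Z(t)\big)_+,\qquad Z=\bar Z+\delta .
\]
The function $\delta$ is bounded on $[0,T]$. As $|G'|=G$ and $Z-Y\ge0$, we have $|G'*Y|=|G'*(Z-Y)|\le Z-G*Y$. Therefore
\begin{equation}\label{eq:key}
|u|\le Z-\Psi+2\lambda\le Z+2\lambda .
\end{equation}

The forward flow of $u$ is Lipschitz in $\xi$, so Lemma \ref{lem:flow}(1) applies. Along a.e.\ characteristic, and as long as $q>0$, put $\tilde Y=v+\Psi(t,y)$. We have
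\[
\frac d{dt}\Psi(t,y)=\frac{U^2}2+P(t,y)+U\big(u_0(y)-U\big).
\]
When we add this to \eqref{eq:riccati}, the terms with $P$ cancel:
\[
\frac{d\tilde Y}{dt}=\theta(U^2-v^2)+Uu_0(y).
\]
By \eqref{eq:key},
\[
U^2-v^2\le2|U|(|U|-v)\le2|U|(Z-\tilde Y+2\lambda).
\]
Using $0<\theta<1$ and \eqref{eq:key} once more, we get
\[
\frac{d\tilde Y}{dt}\le2\theta|U|(Z-\tilde Y)+5\lambda(Z+2\lambda).
\]
Since $\frac d{dt}\bar Z=5\lambda(\bar Z+2\lambda)$, it follows that
\[
\frac d{dt}(\tilde Y-\bar Z)\le-2\theta|U|(\tilde Y-\bar Z)+C\delta(t),
\]
where $C$ depends on $\lambda$ and $\norm u_{L^\infty}$. As $\tilde Y(0)\le\lambda=\bar Z(0)$, we obtain $(\tilde Y-\bar Z)_+\le C\int_0^t\delta\,ds$.

The map $y(t,\cdot)$ is onto, and it sends null sets and the set $\{q=0\}$ to null sets. Hence $\delta(t)\le C\int_0^t\delta\,ds$ for a.e.\ $t$, and so $\delta=0$ a.e. The lemma follows from $u_x\le Y\le\bar Z$, \eqref{eq:key} and the continuity of $u$.
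\end{proof}

Suppose that $|u_0|\le\lambda$ and $u_0'\le\lambda$. Then $\norm{u_0'}_{L^1_\ul}\le4\lambda$, so $\norm\Omega_{L^1_\ul}$ and the existence time of Section \ref{sec:exist} are controlled by $\lambda$ alone. By \eqref{eq:ole}, the slope of the resulting solution is bounded from above up to $t=0$.

Now let $u_0\in X_b$ be arbitrary. We apply the construction once, and then iterate it. By Lemma \ref{lem:max}, the later time steps are bounded from below on every bounded time interval. This gives a global dissipative solution. The steps can be chosen uniformly along a sequence that converges in $X_b$, so the continuity proved in Section \ref{sec:cont} extends to all times. The proof of Theorem \ref{thm2} is complete.

\begin{rem}\label{remlast}
The range of $b$ in Theorem \ref{thm2}(1) cannot be enlarged. For $b>1$, consider the peakon-antipeakon solution on the line (see \cite{HGH}):
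\[
u=(1-e^{-2a})^{-\theta}\big(e^{-|x+a|}-e^{-|x-a|}\big),\qquad\dot a=-(1-e^{-2a})^{1-\theta}.
\]
The peaks collide at a finite time $t_*$. Near that time,
\[
a\sim(t_*-t)^{1/\theta},\qquad\norm u_{L^\infty}\sim a^{1-\theta},\qquad\norm u_{H^1}^2\lesssim a^{1-2\theta}.
\]
If $b>3$, the amplitude blows up. If $1<b<3$, then $u\to0$ and $u\in L^2(0,t_*;H^1)$. So $u(t_*-t,-x)$ is a nonzero weak solution with zero datum.

For $b=3$, apply Section \ref{sec:DP} to the function $M_0$ that equals $-1$ at the origin and $0$ elsewhere. The datum is zero, but $M(t,0)\le-1$. Since $u=0$ would give $M=0$, the solution is not zero. It is the analogue of the $N$-wave of the Burgers equation, whose role in non-uniqueness was studied by Liu and Pierre \cite{LP}.
\end{rem}

\end{document}
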